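\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hr}{{\mathcal H}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title[Sign-changing radial solutions and soliton resolution]{Nonexistence of sign-changing radial solutions and soliton resolution for nonlocal critical problems with the Hardy-Leray potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for $N\ge2$, $0<s<1$ and every $\vartheta\ge0$ below the Hardy constant, the problem
\[
(-\Delta)^s u=\vartheta\frac{u}{|x|^{2s}}+|u|^{2_s^*-2}u, \quad u\in \dot{H}^s(\R^N),
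\]
has no sign-changing radial solution: every nontrivial radial solution, real or complex, is the ground state up to phase and scaling. In contrast with the local case, this is not a general property of the one-dimensional equation for the radial profile, and we construct even sign-changing solutions when $N=1$.

We then prove soliton resolution, continuously in time and for data of any size and sign, for the radial energy-critical fractional heat equation, with or without the Hardy potential.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this paper is the equation
\begin{equation}\label{P}
(-\Delta)^s u=\vartheta\frac{u}{|x|^{2s}}+|u|^{2_s^*-2}u, \quad u\in \dot{H}^s(\R^N),
\end{equation}
together with its heat flow. Here $0<s<1$, $N>2s$, $2_s^*:=\frac{2N}{N-2s}$, the operator $(-\Delta)^s$ has symbol $|\xi|^{2s}$, and
\[
0\le\vartheta<\Lambda_{N,s}:=2^{2s}\frac{\Gamma^2(\frac{N+2s}{4})}{\Gamma^2(\frac{N-2s}{4})}.
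\]
Since $\Lambda_{N,s}$ is the best constant in the fractional Hardy inequality, see \cite{Y}, the formula
\[
\|u\|^2:=\int_{\R^N}|\xi|^{2s}|\hat u|^2\,d\xi-\vartheta\int_{\R^N}\frac{|u|^2}{|x|^{2s}}\,dx
\]
defines an equivalent Hilbert norm on the homogeneous Sobolev space $\dot H^s(\R^N)$. We call $\langle\cdot,\cdot\rangle$ its scalar product, and we set
\[
k:=\frac{N-2s}{2},\qquad q:=2^*_s,\qquad p:=q-1,\qquad f(u):=|u|^{p-1}u,\qquad F(u):=\frac{|u|^q}{q}.
\]

\begin{definition}
A real or complex valued $u\in\dot H^s(\R^N)$ is a solution to \eqref{P} if
$\langle u,\varphi\rangle=\int_{\R^N}f(u)\overline\varphi\,dx$ for all $\varphi\in\dot H^s(\R^N)$.
\end{definition}

The scaling $u_\lambda(x):=\lambda^{-k}u(x/\lambda)$ preserves the equation, the norm $\|\cdot\|$ and the $L^q$ norm.

For $s=1$, Terracini \cite{Te} proved that positive solutions are radial and computed them. In that case positivity is not needed once the solution is known to be radial. The Emden-Fowler change of variables gives an autonomous second order ODE, finite energy forces its Hamiltonian to vanish, and an orbit at this level cannot cross zero. Nonradial sign-changing solutions do exist, see \cite{Di} and, for $s<1$, \cite{GM}.

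For $0<s<1$ and $\vartheta=0$, the positive solutions are the translates and rescalings of a multiple of $(1+|x|^2)^{-k}$, by Chen, Li and Ou \cite{CLO}. For $\vartheta>0$, Dipierro, Montoro, Peral and Sciunzi \cite[Theorems 1.5--1.7]{DMPS} proved that a positive solution exists and that all positive solutions are radial and decreasing, and they found their behavior at zero and at infinity. Uniqueness of minimizers is due to Ao, DelaTorre and Gonz\'alez \cite{ADG}, and nondegeneracy in the associated Caffarelli-Kohn-Nirenberg family is studied in \cite{ADG,DGK}. The absence of a classification for \eqref{P} is pointed out in \cite{MMO}.

Throughout the paper, $U$ is a fixed positive radial solution to \eqref{P}.

All the classification results just quoted start from positivity or minimality. As far as we know, it has remained open whether a radial solution can change sign, even for $\vartheta=0$. This is the question one meets in radial problems without a sign condition, such as the nodal Brezis-Nirenberg problem (see \cite{CI}) or energy-critical evolution equations, since any radial solution could appear as a bubble. Our first result answers it.

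\begin{theorem}\label{th:class}
Let $N\ge2$, $0<s<1$ and $0\le\vartheta<\Lambda_{N,s}$. Then \eqref{P} has no sign-changing radial solution. More precisely, every complex valued radial solution $u\not\equiv0$ is of the form $u=e^{i\omega}U_\lambda$, with $\omega\in\R$ and $\lambda>0$.
\end{theorem}

For the proof we choose $\omega$ and $\lambda$ so that $w=e^{-i\omega}u-U_\lambda$ has no leading term at the origin. We then test the equation for $w$ with $rw'+sw$, against the measure $dr/r$. The multiplier $rw'$ is the one behind the monotonicity formula of Cabr\'e and Sire \cite{CS}, which Frank, Lenzmann and Silvestre \cite{FLS} used to prove uniqueness for linear equations with a monotone potential. See also \cite{JZZ,SZZ} for recent uniqueness theorems for positive solutions on the line; in \cite{SZZ} two solutions are compared directly through a Hamiltonian identity.

If $u$ is positive, the multiplier $rw'$ and the convexity of $f$ on $[0,\infty)$ suffice. If $u$ changes sign, convexity fails and the error has the wrong sign. The new point is that the term $sw$ absorbs this error, however large the negative part of $u$ may be, while the nonlocal quadratic form keeps its sign provided that $N\ge2$. This restriction is not an artifact of the method.

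\begin{theorem}\label{th:one}
Let $N=1$ and $0<s<\frac1{10}$. For every sufficiently small $\vartheta>0$, problem \eqref{P} has an even, real valued solution that changes sign.
\end{theorem}

So the phase plane argument of the local case has no general nonlocal counterpart. The solution in Theorem \ref{th:one} is close to a positive bubble minus two concentrated ones, in the spirit of Robert and V\'etois \cite{RV}.

Theorem \ref{th:class} allows us to describe the dynamics of
\begin{equation}\label{H}
\partial_tu+(-\Delta)^s u=\vartheta\frac{u}{|x|^{2s}}+|u|^{2_s^*-2}u,\qquad u(0)=u_0\in\Hr,
\end{equation}
where $\Hr$ is the space of real valued radial functions in $\dot H^s(\R^N)$. This problem has a unique maximal solution $u\in C([0,T);\Hr)$, see Proposition \ref{pr:lwp}. We put $\ell(t):=T-t$ if $T<\infty$, and $\ell(t):=t$ if $T=\infty$.

\begin{theorem}[Soliton resolution]\label{th:res}
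Let $N\ge2$, $0<s<1$, $0\le\vartheta<\Lambda_{N,s}$ and $u_0\in\Hr$. Then either $T<\infty$ and $\|u(t)\|\to\infty$ as $t\to T$, or there are $u^*\in\Hr$, an integer $M\ge0$, signs $\iota_1,\dots,\iota_M\in\{-1,1\}$ and scales $\lambda_1(t),\dots,\lambda_M(t)>0$ such that
\begin{equation}\label{res}
\lim_{t\to T}\bigg(\Big\|u(t)-u^*-\sum_{j=1}^M\iota_jU_{\lambda_j(t)}\Big\|+\sum_{j=1}^M\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\bigg)=0,\qquad\lambda_{M+1}(t):=\ell(t)^{\frac1{2s}}.
\end{equation}
In the second case, $u^*=0$ if $T=\infty$, and $M\ge1$ if $T<\infty$.
\end{theorem}

The limit in \eqref{res} is taken along all times, and no bound is assumed on global solutions. The theorem does not say which values of $M$ and which signs occur; for a construction of finite time bubbling with $\vartheta=0$ we refer to \cite{CWZ}.

Resolution theorems of this form are known for several local equations. We mention the work of Duyckaerts, Kenig and Merle \cite{DKM} on the wave equation, of Jendrej and Lawrie \cite{JL} on the harmonic map flow, and of Aryan \cite{Ar} on \eqref{H} with $s=1$ and $\vartheta=0$. For global solutions of the latter equation, see also Ishiwata \cite{Is}. We know of no earlier result of this kind for $s<1$. Our proof extracts profiles as in Struwe \cite{St} and G\'erard \cite{Ge}. It needs no localized energy estimate, because we only test the equation with differences $u(t)-u(t')$ and their limits, which lie in $L^2$.

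\medskip

\noindent The plan is the following. In Section \ref{sec:asym} we reduce \eqref{P} to an equation on the line and study radial solutions near the origin. Section \ref{sec:class} contains the two main inequalities and the proof of Theorem \ref{th:class}. Theorems \ref{th:one} and \ref{th:res} are proved in Sections \ref{sec:one} and \ref{sec:flow}.

\medskip

\noindent{\bf Notation.} The letters $c$ and $C$ stand for positive constants whose value may change. The $L^r$ norm is $|\cdot|_r$, and the Fourier transform $\mathcal Fv=\hat v$ is unitary. We often use that $k(p-1)=2s$ and $k+s=N/2$. Except in Section \ref{sec:one}, we assume $N\ge2$.

\section{Asymptotic analysis of radial solutions}\label{sec:asym}

\subsection{An equivalent equation on the line}
To a radial function $u=u(r)$ we associate $v(\tau):=e^{k\tau}u(e^\tau)$, $\tau\in\R$. Let
\[
\Psi(z):=2^{2s}\,\frac{\Gamma(\frac{k+2s+z}{2})\,\Gamma(\frac{k+2s-z}{2})}{\Gamma(\frac{k+z}{2})\,\Gamma(\frac{k-z}{2})}.
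\]
The Mellin diagonalization of $(-\Delta)^s$, see \cite{Y,DG}, states that $u\mapsto v$ is an isomorphism from the radial functions in $\dot H^s(\R^N)$ onto $H^s(\R)$, and that
\[
\|u\|^2=|\mathbb S^{N-1}|\int_\R\big(\Psi(i\xi)-\vartheta\big)|\hat v(\xi)|^2\,d\xi .
\]
Also $|u|_q^q=|\mathbb S^{N-1}|\,|v|_q^q$. Since test functions can be averaged over rotations, a radial $u$ solves \eqref{P} if and only if
\begin{equation}\label{L}
\big(\Psi(\partial_\tau)-\vartheta\big)v=f(v),\qquad v\in H^s(\R).
\end{equation}
We call $V$ the solution to \eqref{L} associated with $U$.

The analysis of \eqref{L} through its indicial roots follows the approach of \cite{ACD}. We include the proofs of the facts that we need.

\begin{lemma}\label{le:root}
The function $\Psi-\vartheta$ is holomorphic near the strip $0\le\re z\le N/2$, and it has exactly one zero $\sigma$ in this strip. This zero is simple and $\sigma\in(0,k]$. Moreover $|\Psi(z)|/|\im z|^{2s}\to1$ as $|\im z|\to\infty$, uniformly in the strip.
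\end{lemma}

\begin{proof}
The last assertion is Stirling's formula. With $a_j:=(k+2j)^2$, $b_j:=(k+2j+2s)^2$ and $\zeta:=z^2$, the product formula for $\Gamma$ gives
\[
\Psi(z)=\Lambda_{N,s}\prod_{j\ge0}\frac{1-\zeta/a_j}{1-\zeta/b_j}.
\]
There is no pole in the strip, since $N/2<k+2s$. If $\im\zeta>0$, the argument of the $j$-th factor is minus the angle under which $[a_j,b_j]$ is seen from $\zeta$. These intervals are disjoint and lie in $(0,\infty)$, so the angles have sum in $(0,\pi)$. By this and by conjugation, $\Psi(z)$ can be real only if $\zeta$ is real.

As a function of real $\zeta$, the product has negative derivative on $(-\infty,a_0]$, equals $\Lambda_{N,s}$ at $0$, vanishes at $a_0=k^2$ and is negative on $(a_0,b_0)$. The claim follows.
\end{proof}

Let $L^2_\gamma:=e^{\gamma\tau}L^2(\R)$ and $H^1_\gamma:=e^{\gamma\tau}H^1(\R)$. For $\gamma\in[0,N/2]\setminus\{\sigma\}$, Lemma \ref{le:root} shows that
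\[
G_\gamma g:=e^{\gamma\tau}\mathcal F^{-1}\left[\frac{\mathcal F(e^{-\gamma\tau}g)(\xi)}{\Psi(\gamma+i\xi)-\vartheta}\right]
\]
defines a bounded operator on $L^2_\gamma$ and on $H^1_\gamma$.

\begin{lemma}\label{le:shift}
Let $\gamma\in[0,N/2]\setminus\{\sigma\}$ and $g\in L^2\cap L^2_\gamma$. If $\gamma<\sigma$, then $G_0g=G_\gamma g$. If $\gamma>\sigma$, then
\[
G_0g=G_\gamma g+Ae^{\sigma\tau},\qquad A:=-\frac1{\Psi'(\sigma)}\int_\R e^{-\sigma\tau}g\,d\tau .
\]
\end{lemma}

\begin{proof}
For $g\in C_0^\infty(\R)$ we have
\[
G_\gamma g(\tau)=\frac1{2\pi i}\int_{\re z=\gamma}\frac{e^{z\tau}}{\Psi(z)-\vartheta}\Big(\int_\R e^{-z\tau'}g(\tau')\,d\tau'\Big)dz,
\]
and we apply the residue theorem. The general case follows by density in $L^2\cap L^2_\gamma$.
\end{proof}

\subsection{Regularity and behavior at the origin}

\begin{lemma}\label{le:reg}
Every solution $v$ to \eqref{L} belongs to $H^1(\R)$ and satisfies $|v(\tau)|\le C\min\{1,e^{\sigma\tau/2}\}$. Moreover
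\begin{equation}\label{slope}
|V'|\le kV\quad\text{a.e. in }\R.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\beta$ with $s<\beta<\min\{2s,1\}$. By Stirling's expansion, $(\Psi(i\xi)-\vartheta)^{-1}$ is a smooth symbol of order $-2s$. Hence its convolution kernel is in $L^m(\R)$ whenever $0\le1-\frac1m\le\beta$. By Young's inequality, if $v\in L^r$ with $q\le r<\infty$, then $v\in L^{\tilde r}$ with $\frac1{\tilde r}=\max\{\frac pr-\beta,0\}$. Since $\frac{p-1}{r}\le\frac{2s}N\le s$, we have $\frac pr-\beta\le\frac1r-(\beta-s)$. So $v\in L^\infty$ after finitely many steps. Now $v\in H^a$ with $a\le1$ implies $f(v)\in H^a$ and $v\in H^{a+2s}$. Thus $v\in H^1(\R)$, and $v$ vanishes at $\pm\infty$.

Both $y=v$ and $y=v'$ solve an equation $y=G_0(my)$, where $m(\tau)$ is a real linear map of $\C$ of norm at most $p|v(\tau)|^{p-1}$. By Lemma \ref{le:shift}, $G_0$ is bounded on $Y:=L^2\cap L^2_{\sigma/2}$. Write
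\[
y=G_0(\chi_{\{\tau<-R\}}my)+G_0(\chi_{\{\tau\ge-R\}}my).
\]
The last term is in $Y$. For large $R$, the operator $G_0\chi_{\{\tau<-R\}}m$ is a contraction both on $L^2$ and on $Y$, so $y\in Y$. Therefore $v\in H^1_{\sigma/2}$, which gives the pointwise bound.

If $\vartheta=0$, then $V$ is a translate of $c(\cosh\tau)^{-k}$, and \eqref{slope} is clear. If $\vartheta>0$, both $V(\tau)$ and $V(-\tau)$ correspond to positive solutions to \eqref{P}, which are radially decreasing by \cite[Theorem 1.6]{DMPS}. Thus $e^{-k\tau}V(\tau)$ and $e^{-k\tau}V(-\tau)$ are decreasing, and this is \eqref{slope}.
\end{proof}

\begin{proposition}\label{pr:asym}
Let $v$ solve \eqref{L}, and let $W$ be either $0$ or a translate of $V$. Set $y:=v-W$ and $g:=f(v)-f(W)$. Then the limit
\[
A(y):=\lim_{\tau\to-\infty}e^{-\sigma\tau}y(\tau)
\]
exists in $\C$. If $A(y)=0$, then $y,g\in H^1_{N/2}$ and $y=G_{N/2}\,g$.
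\end{proposition}

\begin{proof}
We have $|Df(v)-Df(W)|\,W\le C(|v|+W)^{p-1}|y|$. Indeed, this follows from the mean value theorem where $|y|\le W/2$, and from $W\le2|y|$ elsewhere. Since $g'=Df(v)y'+(Df(v)-Df(W))W'$, Lemma \ref{le:reg} gives
\[
|g|+|g'|\le C\min\{1,e^{\varepsilon\tau}\}\,(|y|+|y'|),\qquad\varepsilon:=(p-1)\sigma/2.
\]
Hence $y\in H^1_\gamma$ implies $g\in H^1_{\gamma'}$ for $\gamma\le\gamma'\le\gamma+\varepsilon$.

Choose $0=\gamma_0<\gamma_1<\dots<\gamma_n=N/2$, all different from $\sigma$, with steps at most $\varepsilon$. Since $y=G_0g$, Lemma \ref{le:shift} shows by induction that $y\in H^1_{\gamma_j}$ as long as $\gamma_j<\sigma$. For the first $\gamma_j>\sigma$ it gives $y-Ae^{\sigma\tau}\in H^1_{\gamma_j}$, so that $A(y)=A$ exists. The constant $A$ in Lemma \ref{le:shift} does not depend on $\gamma$. Thus, if it vanishes, the induction goes on up to $\gamma_n$.
\end{proof}

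\section{Classification of radial solutions and proof of Theorem \ref{th:class}}\label{sec:class}

\subsection{Two inequalities}
The first inequality concerns the linear part of the equation.

\begin{lemma}\label{le:symbol}
If $N\ge2$, then $\re\big[(2s-i\xi)\,\Psi(\tfrac N2+i\xi)\big]<0$ for every $\xi\in\R$.
\end{lemma}

\begin{proof}
Let $R_n:=\Gamma(\frac{n+s+i\xi}2)/\Gamma(\frac{n-s+i\xi}2)$. From $\Gamma(z+1)=z\Gamma(z)$ we get
\[
\Psi(\tfrac N2+i\xi)=2^{2s}R_N\,\frac{\Gamma(\frac{s-i\xi}2)}{\Gamma(\frac{-s-i\xi}2)}=-2^{2s}\,\frac{s+i\xi}{s-i\xi}\,R_N\overline{R_2}.
\]
The case $\xi=0$ follows, and by conjugation we may assume $\xi>0$. The function
\[
\phi(x):=\arg(x+i\xi)=\frac\pi2-\arctan\frac x\xi
\]
is positive, decreasing and strictly convex on $[0,\infty)$. By Euler's product for $\Gamma$, an argument of $R_n$ is
\[
\alpha_n:=\sum_{j\ge0}\big[\phi(n+2j-s)-\phi(n+2j+s)\big].
\]
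Convexity gives $\alpha_N\le\alpha_2$, and monotonicity gives $\alpha_N>0$ and $\alpha_2\le\phi(2-s)<\phi(s)$. The nonzero number $-(2s-i\xi)\Psi(\frac N2+i\xi)$ has argument
\[
\alpha:=2\phi(s)-\phi(2s)-(\alpha_2-\alpha_N),
\]
and, by strict convexity,
\[
0<\phi(s)-\phi(2s)<\alpha\le2\phi(s)-\phi(2s)<\phi(0)=\frac\pi2.\qedhere
\]
\end{proof}

The second inequality bounds the lack of convexity of $f$ by its monotonicity. For $z\in\C$ and $a\ge0$ we set
\[
D(z,a):=\re\big[f(z)-f(a)-pa^{p-1}(z-a)\big],\qquad Q(z,a):=\re\big[(f(z)-f(a))\overline{(z-a)}\big].
\]
Note that $Q\ge0$, because $f$ is the gradient of the convex function $F$.

\begin{lemma}\label{le:point}
For all $p>1$, $z\in\C$ and $a\ge0$, we have $a\,D(z,a)\ge-\frac{p-1}6\,Q(z,a)$.
\end{lemma}

\begin{proof}
The case $a=0$ is trivial, so by homogeneity we take $a=1$. For fixed $|z|$, both $D$ and $Q$ are affine in $\re z$, so it is enough to consider real $z$. For $z\ge0$ we have $D\ge0$ by convexity. For $z=-x<0$ and $y:=x^p$,
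\[
-D=y-x-(p-1)(x+1),\qquad Q=(x+1)(y+1).
\]
If $x\le1$, then $D\ge0$. If $x>1$, the convexity of $r\mapsto x^r$ gives
\[
\frac{y-x}{p-1}=\frac{\log x}{p-1}\int_1^px^r\,dr\le\frac{x+y}2\log x=\frac{y-x}2\log x+x\log x.
\]
The tangent lines to the logarithm at $3$ and at $6$ show that $\log x\le\frac{x+1}3$ and $\log x\le1+\frac x6$. Hence
\[
\frac{-D}{p-1}\le\frac{(y-x)(x+1)}6+\frac{x^2}6-1\le\frac{(x+1)(y+1)}6.\qedhere
\]
\end{proof}

\subsection{Uniqueness from the origin}

\begin{proposition}\label{pr:cauchy}
In the setting of Proposition \ref{pr:asym}, if $A(v-W)=0$, then $v\equiv W$.
\end{proposition}

\begin{proof}
Let $h:=e^{-N\tau/2}y$ and $g_1:=e^{-N\tau/2}g$. By Proposition \ref{pr:asym}, both functions are in $H^1(\R)$, and $\hat g_1=(\Psi(\frac N2+i\xi)-\vartheta)\hat h$. Plancherel's identity gives
\begin{equation}\label{fourier}
I:=\re\int_\R g_1\,\overline{(h'+2sh)}\,d\tau=\int_\R\Big(\re\big[(2s-i\xi)\Psi(\tfrac N2+i\xi)\big]-2s\vartheta\Big)|\hat h|^2\,d\xi .
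\end{equation}
By Lemma \ref{le:symbol} and $\vartheta\ge0$, we have $I<0$ unless $h\equiv0$. It remains to prove that $I\ge0$.

Put $z:=e^{-k\tau}v$, $a:=e^{-k\tau}W$ and $w:=z-a=e^{s\tau}h$. Then
\[
g_1=e^{s\tau}\big(f(z)-f(a)\big),\qquad h'+2sh=e^{-s\tau}(w'+sw).
\]
The function $B:=F(z)-F(a)-f(a)\re w$ is locally absolutely continuous, and
\[
B'=\re\big[(f(z)-f(a))\overline{w'}\,\big]+a'D(z,a).
\]
By \eqref{slope} we have $0\le-a'\le2ka$. Since $2k(p-1)=4s$, Lemma \ref{le:point} yields $-a'D(z,a)\ge-\frac{2s}3Q(z,a)$. Consequently
\[
\re\big[g_1\overline{(h'+2sh)}\big]=B'-a'D(z,a)+sQ(z,a)\ge B'\quad\text{a.e. in }\R.
\]
Finally,
\[
|B|\le C(|z|+a)^{p-1}|w|^2=C(|v|+W)^{p-1}|h|^2,
\]
which tends to $0$ at $\pm\infty$. Integrating over $[-R,R]$ and letting $R\to\infty$, we get $I\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:class}]
Let $v\not\equiv0$ be the solution to \eqref{L} associated with $u$. Proposition \ref{pr:cauchy} with $W=0$ shows that $A(v)\ne0$ and $A(V)\ne0$. Since $A(V(\cdot-\tau_0))=e^{-\sigma\tau_0}A(V)$, there are $\omega,\tau_0\in\R$ such that $A(e^{-i\omega}v-V(\cdot-\tau_0))=0$. Proposition \ref{pr:cauchy}, applied to the solution $e^{-i\omega}v$, gives $v=e^{i\omega}V(\cdot-\tau_0)$. That is, $u=e^{i\omega}U_\lambda$ with $\lambda=e^{\tau_0}$.
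\end{proof}

\section{Sign-changing solutions in dimension one and proof of Theorem \ref{th:one}}\label{sec:one}

In this section $N=1$ and $s<\frac1{10}$, so that $k=\frac12-s>4s$ and $p<2$.

\subsection{The problem on the circle and the approximate solution}
Write $x=\tan(\frac\theta2+\frac\pi4)$ and $u(x)=(\frac2{1+x^2})^kw(\theta)$. By the conformal covariance of $(-\Delta)^s$, see \cite{Be}, real solutions to \eqref{P} correspond to critical points in $H^s(\mathbb S^1)$ of
\[
J_\vartheta(w):=\frac12(w,w)-\frac\vartheta2\int_{\mathbb S^1}\frac{w^2}{|\cos\theta|^{2s}}-\int_{\mathbb S^1}F(w).
\]
Here $(w_1,w_2):=\int_{\mathbb S^1}w_1Pw_2$ and
\[
Pe^{ij\theta}=\mu_{|j|}e^{ij\theta},\qquad\mu_j:=\frac{\Gamma(j+\frac12+s)}{\Gamma(j+\frac12-s)}.
\]
We write $\|\cdot\|_*$ for the corresponding norm, and we use this scalar product to view $J_\vartheta'$ as a vector and $J''_\vartheta$ as an operator. The sequence $\mu_j$ is strictly increasing and $\mu_1=p\mu_0$.

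We work in the subspace $X$ of even, $\pi$-periodic functions. By symmetry, a critical point of $J_\vartheta$ in $X$ is a critical point in $H^s(\mathbb S^1)$, and it corresponds to an even function $u$.

For $\delta>0$ let $S_\delta w:=(\Phi_\delta')^k\,w\circ\Phi_\delta$, where $\tan\frac{\Phi_\delta(\theta)}2=\frac1\delta\tan\frac\theta2$. These operators form a group, and they preserve $\|\cdot\|_*$ and $|\cdot|_q$. With $b_1:=\mu_0^{1/(p-1)}$, the functions
\[
b_\delta:=S_\delta b_1=b_1\Big(\frac{\delta}{\delta^2\cos^2\frac\theta2+\sin^2\frac\theta2}\Big)^k
\]
solve $Pb_\delta=b_\delta^p$. They satisfy $b_{1/\delta}=b_\delta(\cdot+\pi)$ and $\delta\partial_\delta b_\delta=-kb_1S_\delta(\cos\theta)$. We set
\[
Z_\delta:=b_1-b_\delta-b_{1/\delta}\in X,\qquad T_\delta:=\delta\partial_\delta Z_\delta,\qquad\delta=d\,\vartheta^{\frac1{k-2s}},\qquad\eta:=\vartheta^{\frac k{k-2s}}.
\]
All estimates below are for $\vartheta\to0$, and are uniform for $d$ in compact subsets of $(0,\infty)$.

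\begin{lemma}\label{le:exp}
There are constants $c_1,c_2>0$, and a number $C_\vartheta$ independent of $d$, such that
\[
\|J_\vartheta'(Z_\delta)\|_*^2=o(\eta),\qquad J_\vartheta(Z_\delta)=C_\vartheta+\eta\,(c_1d^k-c_2d^{2s})+o(\eta).
\]
\end{lemma}

\begin{proof}
For real $z_1,z_2,z_3$, a Taylor expansion at the one of largest modulus gives, since $p<2$,
\begin{align*}
\Big|f\Big(\sum_iz_i\Big)-\sum_if(z_i)\Big|&\le C\sum_{i\ne j}|z_iz_j|^{p/2},\\
\Big|F\Big(\sum_iz_i\Big)-\sum_iF(z_i)-\sum_{i\ne j}f(z_i)z_j\Big|&\le C\sum_{i\ne j}|z_iz_j|^{q/2}.
\end{align*}
We take $(z_1,z_2,z_3)=(b_1,-b_\delta,-b_{1/\delta})$. Since $\min\{b_\delta,b_{1/\delta}\}\le C\delta^k$ and $kq=1$,
\[
\int|z_iz_j|^{q/2}\le C\int b_\delta^{q/2}\le C\delta^{1/2}|\log\delta|=o(\eta)\qquad(i\ne j).
\]
By the Sobolev and Hardy inequalities,
\[
\|J'_\vartheta(Z_\delta)\|_*^2\le C\vartheta^2+C(\delta^{1/2}|\log\delta|)^{1+2s}.
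\]
This is $o(\eta)$ because $k>4s$.

From $(z_i,z_j)=\int f(z_i)z_j$ we also get
\[
J_0(Z_\delta)=3J_0(b_1)+2b_1^p\int b_\delta-\int b_\delta^p\,b_{1/\delta}+o(\eta).
\]
Since $2k<1$, the quantity $\delta^{-k}\int b_\delta$ has a finite positive limit. Moreover $\int b_\delta^pb_{1/\delta}=b_1^p\int b_{\delta^2}=O(\delta^{2k})$, by the invariance under $S_\delta$. Finally, since $4k>1$, rescaling near $\theta=0$ and $\theta=\pi$ gives
\[
\int\frac{Z_\delta^2}{|\cos\theta|^{2s}}=\int\frac{b_1^2}{|\cos\theta|^{2s}}+2b_1^2\,\delta^{2s}\int_\R\frac{dy}{(1+y^2/4)^{2k}}+o(\delta^{2s}),
\]
the mixed terms being $O(\delta^k)$. As $\delta^k=\eta d^k$ and $\vartheta\delta^{2s}=\eta d^{2s}$, the expansion follows.
\end{proof}

\subsection{The finite dimensional reduction}
Let $\Pi_\delta$ be the orthogonal projection of $X$ onto $X_\delta:=\{\phi\in X:(\phi,T_\delta)=0\}$. By the group property, $\|T_\delta\|_*$ and $\|\delta\partial_\delta T_\delta\|_*$ are bounded. Also $\|T_\delta\|_*\ge c$, since the scalar product of the two summands of $T_\delta$ is $O(\int b_\delta^pb_{1/\delta})$.

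\begin{lemma}\label{le:inv}
For small $\delta$ and $\vartheta$, we have $\|\Pi_\delta J''_\vartheta(Z_\delta)\phi\|_*\ge c\|\phi\|_*$ for all $\phi\in X_\delta$.
\end{lemma}

\begin{proof}
By the Hardy inequality, it is enough to treat $\vartheta=0$. If the claim fails, there are $\phi_\delta\in X_\delta$ with $\|\phi_\delta\|_*=1$ and $\Pi_\delta J_0''(Z_\delta)\phi_\delta\to0$, along a sequence $\delta\to0$. Observe that
\[
Z_\delta\to b_1\quad\text{and}\quad S_\delta^{-1}Z_\delta=b_{1/\delta}-b_1-b_{1/\delta^2}\to-b_1\quad\text{a.e.},
\]
and that both families are bounded in $L^q$. Hence $f'(Z_\delta)$ and $f'(S_\delta^{-1}Z_\delta)$ tend to the constant $\mu_1$ in $L^{q/p}$. In particular $J_0''(S_\delta^{-1}Z_\delta)\cos\theta\to0$, and so $J_0''(Z_\delta)T_\delta\to0$. Since $J_0''(Z_\delta)$ is self-adjoint, it follows that $J_0''(Z_\delta)\phi_\delta\to0$.

Testing with smooth functions, we see that all weak limits of $\phi_\delta$ and of $S_\delta^{-1}\phi_\delta$ solve $P\phi=\mu_1\phi$. So they are combinations of $\cos\theta$ and $\sin\theta$. Those of $\phi_\delta$ are $\pi$-periodic, hence zero. Those of $S_\delta^{-1}\phi_\delta$ are even, and they are orthogonal to $\cos\theta$ because
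\[
0=(\phi_\delta,T_\delta)=2kb_1(S_\delta^{-1}\phi_\delta,\cos\theta).
\]
So they vanish too. By the compact embedding in $L^2$,
\[
\int f'(Z_\delta)\phi_\delta^2\le p\int(b_1^{p-1}+2b_\delta^{p-1})\phi_\delta^2=\mu_1\big(|\phi_\delta|_2^2+2|S_\delta^{-1}\phi_\delta|_2^2\big)\to0.
\]
Thus $(J_0''(Z_\delta)\phi_\delta,\phi_\delta)\to1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:one}]
By Lemma \ref{le:inv}, the self-adjoint operator $\Pi_\delta J_\vartheta''(Z_\delta)$ on $X_\delta$ has a uniformly bounded inverse. Moreover $J''_\vartheta$ is uniformly H\"older continuous, with exponent $p-1$. The contraction principle then gives a unique small $\phi_\delta\in X_\delta$, and a number $m_\delta$, such that
\[
J'_\vartheta(Z_\delta+\phi_\delta)=m_\delta T_\delta,\qquad\|\phi_\delta\|_*\le C\|J'_\vartheta(Z_\delta)\|_*.
\]
By the implicit function theorem, $\phi_\delta$ is $C^1$ in $\delta$. Lemma \ref{le:exp} yields
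\[
J_\vartheta(Z_\delta+\phi_\delta)=C_\vartheta+\eta\,(c_1d^k-c_2d^{2s})+o(\eta).
\]
Since $k>2s$, the function $c_1d^k-c_2d^{2s}$ has a strict minimum at some $d_0>0$. So, for small $\vartheta$, the left hand side has a critical point with $d\in(d_0/2,2d_0)$. Differentiating also the relation $(\phi_\delta,T_\delta)=0$, we find at this point
\[
0=m_\delta\,(T_\delta,T_\delta+\delta\partial_\delta\phi_\delta)=m_\delta\big(\|T_\delta\|_*^2-(\delta\partial_\delta T_\delta,\phi_\delta)\big).
\]
Hence $m_\delta=0$, and $Z_\delta+\phi_\delta$ is a critical point of $J_\vartheta$. It changes sign, because $|\phi_\delta|_q\to0$, while the positive and negative parts of $Z_\delta$ have $L^q$ norms bounded away from zero.
\end{proof}

\section{The heat flow and proof of Theorem \ref{th:res}}\label{sec:flow}

\subsection{The Cauchy problem and the energy}
Let $E(u):=\frac12\|u\|^2-\frac1q|u|_q^q$.

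\begin{definition}
A solution to \eqref{H} on $[0,T)$ is a function $u\in C([0,T);\Hr)$ with $u(0)=u_0$ and $u-u_0\in H^1(0,T';L^2(\R^N))$ for all $T'<T$, such that, for a.e. $t$,
\begin{equation}\label{weak}
\int_{\R^N}\partial_tu\,\varphi\,dx=-E'(u(t))\varphi\quad\text{for all }\varphi\in\Hr\cap L^2,
\end{equation}
and such that $E(u(t))+\int_0^t|\partial_tu|_2^2\,dt'=E(u_0)$ for all $t<T$.
\end{definition}

\begin{proposition}\label{pr:lwp}
For each $u_0\in\Hr$, problem \eqref{H} has a unique maximal solution. If $T<\infty$, then $u(t)$ does not converge in $\Hr$ as $t\to T$.
\end{proposition}

\begin{proof}
Let $K\subset\Hr$ be compact. A function close to $K$ is the sum of a uniformly bounded function and of one that is small in $L^q$. By the H\"older and Sobolev inequalities, there are $\delta,C_0>0$ such that
\begin{equation}\label{semiconvex}
\int f'(w)\varphi^2\le\tfrac12\|\varphi\|^2+C_0|\varphi|_2^2\qquad\text{if }\operatorname{dist}(w,K)\le\delta\text{ and }\varphi\in\Hr\cap L^2.
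\end{equation}
Uniqueness follows from \eqref{semiconvex} and Gronwall's lemma, applied to the $L^2$ norm of the difference of two solutions.

For existence, take $K=\{u_0\}$. On radial $L^2$ functions, define $\mathcal E(h):=E(u_0+h)$ if $\|h\|\le\delta$, and $\mathcal E(h):=+\infty$ otherwise. By \eqref{semiconvex},
\[
\mathcal E(h)=\tfrac14\|h\|^2-\tfrac{C_0}2|h|_2^2+\mathcal E_1(h),
\]
with $\mathcal E_1$ convex and lower semicontinuous in $L^2$. The theory of gradient flows of convex functionals with Lipschitz perturbations \cite[Chapter III]{Br} provides $h\in H^1_{\rm loc}([0,\infty);L^2)$ with $h(0)=0$ and $-\partial_th\in\partial\mathcal E(h)$, for which the energy identity holds. In particular $\mathcal E(h(t))$ is continuous. As $\|h(t)\|^2$ and $\mathcal E_1(h(t))$ are both lower semicontinuous, both are continuous. So $h$, which is weakly continuous in $\Hr$, is strongly continuous. For small $t$ we then have $\|h(t)\|<\delta$, and the inclusion reduces to \eqref{weak} for $u=u_0+h$.

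If $T<\infty$ and $u(t)$ converged in $\Hr$, we could restart the flow at time $T$, against maximality.
\end{proof}

Fix $\kappa\in(2,q)$. For $w,z\in\Hr$, Young's inequality gives
\begin{equation}\label{coer}
\begin{split}
\kappa E(w)-E'(w)(w-z)&=\big(\tfrac\kappa2-1\big)\|w\|^2+\big(1-\tfrac\kappa q\big)|w|_q^q+\langle w,z\rangle-\int f(w)z\\
&\ge c\|w\|^2-C\big(\|z\|^2+\|z\|^q\big).
\end{split}
\end{equation}
From now on, $u$ is a maximal solution for which the first alternative of Theorem \ref{th:res} fails. That is,
\[
\text{either }T=\infty,\quad\text{or }T<\infty\text{ and }\liminf_{t\to T}\|u(t)\|<\infty.
\]

\begin{lemma}\label{le:diss}
We have $\int_0^T|\partial_tu|_2^2\,dt<\infty$. In particular, $E(u(t))$ has a finite limit as $t\to T$.
\end{lemma}

\begin{proof}
If $T<\infty$, the energy is monotone and is bounded along a sequence $t_n\to T$, so the claim holds. For $T=\infty$ we adapt Levine's argument \cite{Le}. Let $I(t):=\int_0^t|\partial_tu|_2^2\,dt'$ and $y(t):=\frac12|u(t)-u_0|_2^2$, and suppose that $I(t)\to\infty$. Fix $\kappa'\in(2,\kappa)$. By \eqref{weak} and \eqref{coer}, for a.e. large $t$,
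\[
y'=-E'(u)(u-u_0)\ge\kappa I-C\ge\kappa'I.
\]
Also $(y')^2\le2yI'$, so $\kappa'Iy'\le2yI'$. Hence $Iy^{-\kappa'/2}$ is nondecreasing for large $t$, and $y'\ge cy^{\kappa'/2}$. This is impossible on a half-line, since $\kappa'>2$.
\end{proof}

If $T<\infty$, Lemma \ref{le:diss} shows that $u(t)-u_0$ has a limit in $L^2$, which we call $u^*-u_0$. Then $u(t_n)\rightharpoonup u^*$ whenever $t_n\to T$ and $u(t_n)$ is bounded in $\Hr$; in particular $u^*\in\Hr$. In this case we put $z^*:=u^*$. If $T=\infty$, we put $u^*:=0$ and $z^*:=u_0$. In both cases, Lemma \ref{le:diss} and the Cauchy-Schwarz inequality give
\begin{equation}\label{L2}
|u(t)-z^*|_2^2=o(\ell(t))\quad\text{as }t\to T.
\end{equation}

\begin{lemma}\label{le:good}
There is a sequence $\bar t_n\to T$ such that $u(\bar t_n)$ is bounded in $\Hr$ and
\[
E'(u(\bar t_n))\big(u(\bar t_n)-u^*\big)\to0.
\]
\end{lemma}

\begin{proof}
Since $1/\ell$ is not integrable near $T$, there are times $\bar t_n\to T$ at which \eqref{weak} holds and $\ell(\bar t_n)|\partial_tu(\bar t_n)|_2^2\to0$. By \eqref{L2} we have $E'(u(\bar t_n))(u(\bar t_n)-z^*)\to0$, and so $u(\bar t_n)$ is bounded by \eqref{coer}. This ends the proof if $T<\infty$. If $T=\infty$, the functionals $E'(u(\bar t_n))$ are bounded and tend to zero on the dense subspace $\Hr\cap L^2$. Hence $E'(u(\bar t_n))z^*\to0$, and the claim follows.
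\end{proof}

\subsection{Decomposition along arbitrary sequences of times}
Let $\mathcal R_\lambda w:=w_{1/\lambda}$. Note that $|\mathcal R_\lambda w|_2=\lambda^{-s}|w|_2$, and that $\mathcal R_\lambda w\rightharpoonup0$ in $\Hr$ as $|\log\lambda|\to\infty$.

\begin{lemma}\label{le:profile}
Let $t_n\to T$, with $u(t_n)$ bounded in $\Hr$. Suppose that $\mathcal R_{\lambda_n}(u(t_n)-u^*)\rightharpoonup w\ne0$. Then $\lambda_n^{2s}=o(\ell(t_n))$, and $w=\pm U_\lambda$ for some $\lambda>0$.
\end{lemma}

\begin{proof}
Suppose that $\lambda_n^{2s}\ge c\,\ell(t_n)$ along a subsequence. Then $\mathcal R_{\lambda_n}(u(t_n)-z^*)\to0$ in $L^2$, by \eqref{L2}. If $T<\infty$, this gives $w=0$. If $T=\infty$, then $\lambda_n\to\infty$ and $\mathcal R_{\lambda_n}z^*\rightharpoonup0$, so again $w=0$. This proves the first claim. Since either $u^*=0$ or $\lambda_n\to0$, we also have $\mathcal R_{\lambda_n}u(t_n)\rightharpoonup w$.

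Let $\varepsilon_n:=\int_{t_n}^T|\partial_tu|_2^2\,dt\to0$. For large $n$, the interval $[t_n,t_n+\lambda_n^{2s}]$ lies in $[0,T)$. It contains a time $t_n'$ at which \eqref{weak} holds and
\[
|\partial_tu(t_n')|_2^2\le\lambda_n^{-2s}\varepsilon_n,\qquad|u(t_n')-u(t_n)|_2^2\le\lambda_n^{2s}\varepsilon_n.
\]
Thus $|E'(u(t_n'))(u(t_n')-u(t_n))|\le\varepsilon_n$, and \eqref{coer} with $z=u(t_n)$ shows that $u(t_n')$ is bounded in $\Hr$. It follows that $w_n:=\mathcal R_{\lambda_n}u(t_n')\rightharpoonup w$. For $\varphi\in\Hr\cap L^2$,
\[
|E'(w_n)\varphi|=|E'(u(t_n'))\varphi_{\lambda_n}|\le\varepsilon_n^{1/2}|\varphi|_2\to0.
\]
So $w$ is a real radial solution to \eqref{P}, and Theorem \ref{th:class} applies.
\end{proof}

We write $\Theta:=\|U\|^2=|U|_q^q$.

\begin{proposition}\label{pr:seq}
Let $t_n\to T$, with $u(t_n)$ bounded in $\Hr$. Along a subsequence, there are $M\ge0$, signs $\iota_j$ and scales $\lambda_{j,n}$ such that
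\begin{equation}\label{dec}
u(t_n)=u^*+\sum_{j=1}^M\iota_jU_{\lambda_{j,n}}+r_n,
\end{equation}
with $|r_n|_q\to0$ and $\lambda_{j,n}/\lambda_{j+1,n}\to0$ for $1\le j\le M$, where $\lambda_{M+1,n}:=\ell(t_n)^{1/(2s)}$. Moreover
\begin{equation}\label{split}
|u(t_n)|_q^q=|u^*|_q^q+M\Theta+o(1),\qquad\|u(t_n)\|^2=\|u^*\|^2+M\Theta+\|r_n\|^2+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Since $\frac12-\frac1q=\frac sN<s$, the embedding $H^s(0,1)\subset L^q(0,1)$ is compact, and
\[
|v|_q^q\le C\|v\|_{H^s(\R)}^2\,\sup_{j\in\mathbb Z}\|v\|_{L^q(j,j+1)}^{q-2}.
\]
The isomorphism of Section \ref{sec:asym} turns scalings into translations. Hence, if a bounded sequence in $\Hr$ does not tend to zero in $L^q$, then a subsequence has a nonzero weak limit after rescaling.

We argue by induction, starting from $M=0$ and passing to subsequences when needed. Suppose that \eqref{dec} holds with $|\log(\lambda_{i,n}/\lambda_{j,n})|\to\infty$ for $i\ne j$, and with $\mathcal R_{\lambda_{j,n}}r_n\rightharpoonup0$, for $i,j\le M$. Then
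\[
\|u(t_n)-u^*\|^2=M\Theta+\|r_n\|^2+o(1).
\]
If $|r_n|_q\not\to0$, take $\lambda_n$ with $\mathcal R_{\lambda_n}r_n\rightharpoonup w\ne0$. Necessarily $|\log(\lambda_n/\lambda_{j,n})|\to\infty$ for $j\le M$, so $w$ is also the weak limit of $\mathcal R_{\lambda_n}(u(t_n)-u^*)$. By Lemma \ref{le:profile}, after multiplying $\lambda_n$ by a constant, $w=\pm U$. We can thus add one more term to \eqref{dec}.

Since $M\Theta$ stays bounded, the procedure stops, and then $|r_n|_q\to0$. We order the scales; the condition on the largest one comes from Lemma \ref{le:profile}. Finally, either $u^*=0$ or $u(t_n)-u^*$ tends to zero weakly and a.e. So \eqref{split} follows from the separation of the scales and the Brezis-Lieb lemma \cite{BL}.
\end{proof}

\subsection{Proof of Theorem \ref{th:res}}
The function $|u(t)|_q^q$ is continuous, so its limit points as $t\to T$ form an interval in $[0,\infty]$. By Lemma \ref{le:good}, this interval contains a finite point. Since $E(u(t))\le E(u_0)$, any sequence $u(t_n)$ that is bounded in $L^q$ is bounded in $\Hr$. Hence, by \eqref{split}, all finite limit points lie in the discrete set $\{|u^*|_q^q+M\Theta:M=0,1,2,\dots\}$. Therefore the interval is a single finite point.

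It follows that $u$ is bounded in $\Hr$, that Proposition \ref{pr:seq} applies to every sequence $t_n\to T$, and that $M$ does not depend on the sequence. By Lemma \ref{le:diss}, $\|u(t)\|^2$ converges as well. So, by \eqref{split}, $\rho:=\lim\|r_n\|^2$ exists and does not depend on the sequence either.

We compute $\rho$ along the times $\bar t_n$ of Lemma \ref{le:good}. Since either $u^*=0$ or $u(\bar t_n)\rightharpoonup u^*$, we have $E'(u(\bar t_n))u^*\to\|u^*\|^2-|u^*|_q^q$. By \eqref{split},
\[
0=\lim_{n\to\infty}\Big(\|u(\bar t_n)\|^2-|u(\bar t_n)|_q^q-E'(u(\bar t_n))u^*\Big)=\rho.
\]
Thus $r_n\to0$ in $\Hr$ in every decomposition given by Proposition \ref{pr:seq}.

It remains to show that the signs do not depend on the sequence. For $\iota\in\{-1,1\}^M$, let $d_\iota(t)$ be the infimum over $\lambda_1,\dots,\lambda_M>0$ of the expression in parentheses in \eqref{res}. Each $d_\iota$ is upper semicontinuous, and we have proved that $\min_\iota d_\iota(t)\to0$ as $t\to T$.

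Suppose that $d_\iota(t_n)\to0$ and $d_{\iota'}(t_n)\to0$ along some sequence. Then two sums of $M$ bubbles with separated scales differ by $o(1)$ in $\Hr$. Rescaling at each scale of the first sum and taking weak limits, we find a bubble of the second sum with comparable scale and the same sign. This correspondence preserves the order of the scales, so $\iota=\iota'$.

Hence, for some small $\varepsilon>0$, the open sets $\{t\in(0,T):d_\iota(t)<\varepsilon\}$ are pairwise disjoint. They cover an interval $(t_0,T)$, so one of them contains it. For that $\iota$ we have $d_\iota(t)\to0$, which gives \eqref{res}.

Finally, if $T<\infty$ and $M=0$, then $u(t)\to u^*$ in $\Hr$, against Proposition \ref{pr:lwp}. \qed

\begin{thebibliography}{99}

\bibitem{ACD} W. Ao, H. Chan, A. DelaTorre, M. A. Fontelos, M. d. M. Gonz\'alez, J. Wei, \emph{ODE-methods in non-local equations}, arXiv:1910.14512.

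\bibitem{ADG} W. Ao, A. DelaTorre, M. d. M. Gonz\'alez, \emph{Symmetry and symmetry breaking for the fractional Caffarelli-Kohn-Nirenberg inequality}, J. Funct. Anal. 282 (2022).

\bibitem{Ar} S. Aryan, \emph{Soliton resolution for the energy-critical nonlinear heat equation in the radial case}, preprint (2024).

\bibitem{Be} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser-Trudinger inequality}, Ann. of Math. 138 (1993).

\bibitem{Br} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.

\bibitem{BL} H. Brezis, E. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}, Proc. Amer. Math. Soc. 88 (1983).

\bibitem{CS} X. Cabr\'e, Y. Sire, \emph{Nonlinear equations for fractional Laplacians I: Regularity, maximum principles, and Hamiltonian estimates}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).

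\bibitem{CWZ} G. Chen, J. Wei, Y. Zhou, \emph{Finite time blow-up for the fractional critical heat equation in $\R^n$}, Nonlinear Anal. 193 (2020).

\bibitem{CLO} W. Chen, C. Li, B. Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. 59 (2006).

\bibitem{CI} G. Cora, A. Iacopetti, \emph{On the structure of the nodal set and asymptotics of least energy sign-changing radial solutions of the fractional Brezis-Nirenberg problem}, Nonlinear Anal. 176 (2018).

\bibitem{DG} A. DelaTorre, M. d. M. Gonz\'alez, \emph{Isolated singularities for a semilinear equation for the fractional Laplacian arising in conformal geometry}, arXiv:1504.03493.

\bibitem{DGK} N. De Nitti, F. Glaudo, T. K\"onig, \emph{Non-degeneracy, stability and symmetry for the fractional Caffarelli-Kohn-Nirenberg inequality}, arXiv:2403.02303.

\bibitem{Di} W. Y. Ding, \emph{On a conformally invariant elliptic equation on $\R^n$}, Comm. Math. Phys. 107 (1986).

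\bibitem{DMPS} S. Dipierro, L. Montoro, I. Peral, B. Sciunzi, \emph{Qualitative properties of positive solutions to nonlocal critical problems involving the Hardy-Leray potential}, Calc. Var. Partial Differential Equations 55 (2016).

\bibitem{DKM} T. Duyckaerts, C. Kenig, F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).

\bibitem{FLS} R. L. Frank, E. Lenzmann, L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{GM} D. Garrido, M. Musso, \emph{Entire sign-changing solutions with finite energy to the fractional Yamabe equation}, Pacific J. Math. 283 (2016).

\bibitem{Ge} P. G\'erard, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. 3 (1998).

\bibitem{Is} M. Ishiwata, \emph{On the soliton decomposition of solutions for the energy critical parabolic equation}, RIMS K\^oky\^uroku (2018).

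\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Bubble decomposition for the harmonic map heat flow in the equivariant case}, Calc. Var. Partial Differential Equations 62 (2023).

\bibitem{JZZ} Y. Jiang, X. Zeng, H. S. Zhou, \emph{Uniqueness and nondegeneracy of positive solutions for a class of fractional Schr\"odinger equations in $\R$}, arXiv:2611.20376.

\bibitem{Le} H. A. Levine, \emph{Some nonexistence and instability theorems for solutions of formally parabolic equations of the form $Pu_t=-Au+\mathcal F(u)$}, Arch. Rational Mech. Anal. 51 (1973).

\bibitem{MMO} E. Mainini, D. Mukherjee, R. Ognibene, \emph{On fractional critical problems with multi-polar Hardy potentials}, arXiv:2604.27492.

\bibitem{RV} F. Robert, J. V\'etois, \emph{Sign-changing blow-up for scalar curvature type equations}, Comm. Partial Differential Equations 38 (2013).

\bibitem{St} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984).

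\bibitem{SZZ} X. Su, C. Zhang, J. Zhang, \emph{Uniqueness of positive solutions of mixed Laplacian and fractional Laplacian in $\R$}, arXiv:2611.12035.

\bibitem{Te} S. Terracini, \emph{On positive entire solutions to a class of equations with a singular coefficient and critical exponent}, Adv. Differential Equations 1 (1996).

\bibitem{Y} D. Yafaev, \emph{Sharp constants in the Hardy-Rellich inequalities}, J. Funct. Anal. 168 (1999).

\end{thebibliography}

\end{document}
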